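\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bk}{{\mathbf{k}}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\hD}{\widehat{D}}

\begin{document}

\title{Algebraic dynamics and Pl\"ucker inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a dominant rational self-map of a $d$-dimensional projective variety we attach $d+1$ intersection numbers, which play the role of the coefficients of a characteristic polynomial. We obtain three results.
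(1) These numbers determine every dynamical degree up to a factor depending only on $d$, and the constant in the lower bound is optimal. Hence $O(d/\epsilon)$ as the order of the iterate suffices to compute the dynamical degrees with relative error $\epsilon$, whatever the map.
(2) For each self-map of $\P^d_{\Q}$, the dynamical degrees can be computed with polynomial storage, and those of the reduction modulo $p$ approach them at a rate $(\log p)^{-c}$.
(3) We find the optimal upper and lower bounds for the growth of all mixed degrees, and for the volume of the iterated graph.

The proofs rest on a Pl\"ucker inequality for nef line bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a geometrically integral projective variety of dimension $d\geq 1$ over a field $\bk$, $f:X\dashrightarrow X$ is a dominant rational map, and $L$ is a big and nef line bundle on $X$. The dynamical degrees of $f$ are defined as limits. We show that they can be read off from the first $d$ iterates, up to an error which does not depend on $f$.

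\subsection{Dynamical degrees and mixed degrees}
Write $L_m:=(f^m)^*L$, viewed on a sufficiently high birational model of $X$. Following Xie \cite{Xie24}, we call the positive integers $(L_{m_1}\cdots L_{m_d})$ the \emph{mixed degrees} of $f$. They include the ordinary degrees $\deg_if^n:=(L_n^i\cdot L_0^{d-i})$. The \emph{dynamical degrees}
$$\la_i=\la_i(f):=\lim_{n\to\infty}(\deg_if^n)^{1/n},\qquad i=0,\dots,d,$$
exist, do not depend on $L$, and form a log-concave sequence \cite{DS05,Tru20,Dan20}. So the ratios $\mu_i:=\la_i/\la_{i-1}$ satisfy $\mu_1\geq\dots\geq\mu_d>0$. We call $i$ a \emph{break} of $f$ if $i\in\{0,d\}$ or $\mu_i>\mu_{i+1}$. Between two consecutive breaks, $\log\la_i$ is an affine function of $i$.

For $i=0,\dots,d$, set
$$D_i=D_i(f):=\frac{(L_0\cdots L_{d-i-1}\cdot L_{d-i+1}\cdots L_d)}{(L_0\cdots L_{d-1})}.$$
The numerator is the product of $L_0,\dots,L_d$ with $L_{d-i}$ left out. Thus $D_0=1$ and $D_d=\la_d$. On a surface, $D_1=\deg_1f^2/\deg_1f$. Put
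$$q_i:=\sqrt{D_i},\qquad x_j:=\sqrt{\mu_j},\qquad x_0:=+\infty,\quad x_{d+1}:=0.$$

Our main theorem says that the $q_i$ and the $x_j$ obey classical inequalities between the moduli of the coefficients and of the roots of a monic complex polynomial. We write $s_\nu$ for the Schur polynomials and $\sigma_i$ for the elementary symmetric polynomials.

\begin{thm}\label{thmmain}
The following statements hold.
\begin{enumerate}
\item For all integers $\nu_1\geq\dots\geq\nu_d\geq0$,
$$(L_{\nu_1+d-1}\cdot L_{\nu_2+d-2}\cdots L_{\nu_d})\leq s_\nu(x_1,\dots,x_d)^2\,(L_{d-1}\cdots L_0).$$
In particular $q_i\leq\sigma_i(x_1,\dots,x_d)$.
\item For every $T>0$,
$$\prod_{j=1}^d\max\{1,x_j/T\}\leq\max\Big\{1,\ \sum_{j=1}^dq_jT^{-j}\Big\}.$$
\item If $T>0$ and $q_iT^{-i}>\sum_{j\neq i}q_jT^{-j}$, then $x_{i+1}<T<x_i$.
\end{enumerate}
\end{thm}

For polynomials, (2) combines bounds of Cauchy and Mahler, and (3) is Pellet's theorem; see \cite{Mar66,Mah60}. All three statements are sharp in every dimension (Example \ref{exeabelian}).

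\subsection{Algorithm to compute the dynamical degrees}
Xie \cite[Theorem 1.4]{Xie24} gave the first algorithm which computes the $\la_i$ to any precision from finitely many mixed degrees. It searches through a countable set of parameters until certain inequalities hold, and it comes with no bound on the number of iterates used.

\subsubsection{Our results}
Let $\hD_0,\dots,\hD_d$ be the least log-concave sequence with $\hD_i\geq D_i$. Explicitly, $\hD_i$ is the maximum of $D_i$ and of the numbers $(D_a^{b-i}D_b^{i-a})^{1/(b-a)}$ with $a<i<b$.

\begin{thm}\label{thmalgo}
Let $n\geq1$.
\begin{enumerate}
\item For $i=0,\dots,d$,
$$\binom di^{-2}\hD_i(f^n)\leq\la_i^n\leq d^2\,\hD_i(f^n).$$
The constant on the left is optimal.
\item For $i=1,\dots,d-1$,
$$\Big|\Big(\frac{D_i(f^n)}{\la_i^n}\Big)^{1/2}-1\Big|\leq4^{d+2}\Big(\frac{\mu_{i+1}}{\mu_i}\Big)^{n/2}.$$
\end{enumerate}
\end{thm}

This replaces the search by a formula. Given $\epsilon\in(0,1]$, take $n:=\lceil6d/\epsilon\rceil$, compute the $d+1$ mixed degrees which define the $D_j(f^n)$, and set
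$$\widetilde\la_i:=\Big(\binom di^{-2}\hD_i(f^n)\Big)^{1/n}.$$
Then $\widetilde\la_i\leq\la_i\leq16^{d/n}\widetilde\la_i\leq(1+\epsilon)\widetilde\la_i$. The number $n$ does not depend on $\bk$, $X$, $f$ or $L$. For polynomials, this is Graeffe's method combined with Ostrowski's Newton polygon \cite{Ost40}.

Silverman asked whether $l$ binary digits of the $\la_i$ can be computed with $O(l^e)$ storage \cite[Question 1.15]{Xie24}. The answer is yes for each self-map of $\P^d_\Q$.

\begin{thm}\label{thmstorage}
There are an absolute constant $e$ and an algorithm with the following property. Given a dominant rational map $f:\P^d_\Q\dashrightarrow\P^d_\Q$, its set of breaks, and $l\geq1$, the algorithm computes all the $\la_i(f)$ to within $2^{-l}$ using $O_f(l^e)$ bits of storage. To compute $\la_i(f)$ at a break $i$, the set of breaks is not needed.
\end{thm}

\subsubsection{Previous results}
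For surfaces, Xie proved $\la_1\geq\deg_1f^2/(4\deg_1f)$ \cite[Theorem 1.6]{Xie24}. Theorem \ref{thmalgo}(1) extends this to every dimension and codimension, and shows that $4$ cannot be lowered.

The closest earlier work is by Hu \cite{Hu26}. If $a<b$ are consecutive breaks and $a\leq i\leq b$, he proves that
\begin{equation}\label{eqhu}
\deg_if^n=O\big(n^{2(i-a)(b-i)}\la_i^n\big).
\end{equation}
At a break he proves that $\deg_if^n/\la_i^n$ converges exponentially fast to a positive limit, extending \cite{BFJ08,DF21}. The constants in these results depend on $f$ and $L$, while those of Theorem \ref{thmalgo} depend only on $d$. For one fixed map, Hu's convergence theorem could replace Theorem \ref{thmalgo}(2) in the proof of the storage bound.

\subsection{Lower semi-continuity of dynamical degrees}
Since our constants are uniform, we can compare two different maps.

\begin{thm}\label{thmstable}
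There are $C>0$ and $\theta\in(0,1)$, depending only on the dynamical degrees of $f$, with the following property. Let $(X',f',L')$ be another triple of dimension $d$, over any field. If for some $n\geq1$ we have $D_j(f'^n)=D_j(f^n)$ for all $j$, then $\la_i(f')\geq\la_i(f)-C\theta^n$ for all $i$.
\end{thm}

In a family, each mixed degree is constant on a dense open subset of the base and can only drop under specialization \cite[Lemma 5.5]{Xie24}. So Theorem \ref{thmstable} is a quantitative form of the lower semi-continuity theorem \cite[Theorem 1.8]{Xie24}. Over $\Z$, it gives a rate for the convergence proved in \cite[Corollary 1.9]{Xie24}.

\begin{cor}\label{cormodp}
Let $f:\P^d_\Q\dashrightarrow\P^d_\Q$ be dominant, and let $f_p$ be its reduction modulo $p$. There is $c>0$ such that, for all large primes $p$ and all $i$,
$$0\leq\la_i(f)-\la_i(f_p)\leq(\log p)^{-c}.$$
\end{cor}

\subsection{Growth of mixed degrees}
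The mixed degrees were estimated up to subexponential factors in \cite[Corollary 3.4]{Xie24}. We find the best possible factors.

\begin{thm}\label{thmgrowth}
There is $C=C(X,f,L)\geq1$ such that, for all $m_1\geq\dots\geq m_d\geq0$,
$$C^{-1}\leq\frac{(L_{m_1}\cdots L_{m_d})}{\mu_1^{m_1}\cdots\mu_d^{m_d}}\leq C\prod_{j<k,\ \mu_j=\mu_k}(1+m_j-m_k)^2.$$
For every possible set of breaks, each bound is attained up to a constant factor.
\end{thm}

\begin{cor}\label{corvolume}
Set $\Lambda:=\max_i\la_i$ and $r:=\#\{j\mid\mu_j=1\}$. There is $C\geq1$ such that, for all $n\geq1$,
$$C^{-1}n^r\Lambda^n\leq\big((L_0+\dots+L_{n-1})^d\big)\leq Cn^{r^2}\Lambda^n.$$
Both exponents are optimal for all $0\leq r\leq d$.
\end{cor}

The middle term is the volume of the graph of $(f,\dots,f^{n-1})$. The best earlier upper bound had the exponent $(r^3+2r)/3$ in place of $r^2$ \cite[Remark 1.4]{Hu26}, which is larger for $r\geq3$. Hu's estimate (\ref{eqhu}) is the case of Theorem \ref{thmgrowth} in which the $m_j$ take two values. For automorphisms with $\la_1=1$, the exponent $d^2$ and the sharp total degree of the mixed degrees are due to Hu and Jiang; see \cite[Theorem 1.7]{HJ26} and the references there.

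\subsection{Strategy of the proof}
The idea of deducing recursive inequalities for the $L_m$ from Siu's inequality comes from \cite{Xie24}. We apply Siu's inequality to a sum of pencils. This shows that square roots of intersection numbers of nef line bundles satisfy the Pl\"ucker relations, with each equality replaced by a polygon inequality (Theorem \ref{thmplucker}). A maximum principle then compares the mixed degrees with generalized Vandermonde determinants, for which the relations are equalities.

The three-term case of Theorem \ref{thmplucker} is the known Ptolemy inequality \cite{HHMWW,BHKL}. Hu and Jiang brought it into dynamics, together with maximum principles \cite{HJ26,Hu26}. Our proof of Theorem \ref{thmmain} uses relations with up to $d+1$ terms, for which we know no earlier reference. Other inequalities between such intersection numbers are studied in \cite{HMWX}.

\subsection{Further problems}
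We do not claim that the constant $d^2$ in Theorem \ref{thmalgo}(1) is optimal. It could be replaced by $d+1$ if the analogue of Landau's inequality held.

\begin{que}
Is $\prod_j\max\{1,\mu_j/t\}\leq\sum_jD_jt^{-j}$ for every $t>0$?
\end{que}

We also do not know whether the set of breaks can be removed from the input in Theorem \ref{thmstorage}, nor whether this set is computable. The gap problem \cite[Question 1.16]{Xie24} is not settled here. Finally, our use of pencils is algebraic, so unlike \cite{Hu26} we say nothing about non-projective K\"ahler manifolds.

\section{Birational models}\label{secmodels}
Intersection numbers do not change under extension of $\bk$, so we assume that $\bk$ is algebraically closed. By a \emph{class} we mean an $\R$-line bundle on some projective birational model of $X$, identified with its pullbacks to higher models. Finitely many classes can always be intersected on a common model. We write $A\leq B$ if $B-A$ is pseudo-effective. In that case $(A\cdot H_2\cdots H_d)\leq(B\cdot H_2\cdots H_d)$ for all nef $H_2,\dots,H_d$.

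\subsection{Siu's inequalities}
We use two known inequalities for nef classes. The first is Siu's inequality in codimension $i$, with the constant of Jiang and Li \cite[Theorem 3.5]{JL23} (see also \cite{Dan20}):
\begin{equation}\label{eqsiu}
(A^i\cdot H_1\cdots H_{d-i})(M^d)\leq\binom di(A^i\cdot M^{d-i})(M^i\cdot H_1\cdots H_{d-i}).
\end{equation}
The second is the Khovanskii--Teissier inequality \cite[Section 1.6]{Laz04}:
\begin{equation}\label{eqkt}
(A_1\cdots A_d)^d\geq(A_1^d)\cdots(A_d^d).
\end{equation}

\begin{rem}\label{remfreeze}
Let $N_1,\dots,N_{d-r}$ be nef classes, with $r\geq1$. The $r$-dimensional versions of (\ref{eqsiu}), (\ref{eqkt}) and Theorem \ref{thmplucker} below hold on $X$ once the factor $N_1\cdots N_{d-r}$ is inserted in every intersection number. Indeed, by continuity and homogeneity we may assume that the $N_j$ are very ample on a common model. By Bertini's theorem, their product is then a positive multiple of an $r$-dimensional subvariety, and we restrict to it. We call this \emph{freezing} $N_1\cdots N_{d-r}$.
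\end{rem}

\subsection{A Pl\"ucker inequality}

\begin{thm}\label{thmplucker}
Let $A_0,\dots,A_d$ and $H_2,\dots,H_d$ be nef classes. Set
$$a_j:=(A_j\cdot H_2\cdots H_d),\qquad c_j:=(A_0\cdots A_{j-1}\cdot A_{j+1}\cdots A_d).$$
Then
$$\sqrt{a_0c_0}\leq\sum_{j=1}^d\sqrt{a_jc_j}.$$
\end{thm}

\begin{proof}
Both sides are continuous, and homogeneous of degree $1/2$ in each class. After replacing $X$ by a model, we may therefore assume that all the classes are very ample line bundles on $X$. In particular $a_j,c_j>0$.

For $j=1,\dots,d$, choose sections $\alpha_j$ of $A_j$ whose common zero set $Z$ is finite. Choose sections $\beta_j$ of $A_j$ which vanish at no point of $Z$. Let $\pi:Y\to X$ be the closure of the graph of
$$([\alpha_1:\beta_1],\dots,[\alpha_d:\beta_d]):X\dashrightarrow(\P^1)^d,$$
and let $P_j$ be the pullback to $Y$ of $\sO(1)$ from the $j$-th factor. Then $P_j$ is nef and $P_j^2=0$. We have $\pi^*A_j=P_j+E_j$, where $E_j$ is the effective Cartier divisor defined by the ideal $(\alpha_j,\beta_j)$. So $P_j\leq A_j$.

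Dividing $\pi^*\alpha_j$ by the equation of $E_j$ gives a section $\alpha_j'$ of $P_j$. The common zeros of $\alpha_1',\dots,\alpha_d'$ lie over $Z$. Over a neighbourhood of $Z$, the map $\pi$ is an isomorphism, the $E_j$ are empty, and $\alpha_j'$ and $\alpha_j$ define the same divisor. Hence
$$(P_1\cdots P_d)=(A_1\cdots A_d)=c_0.$$

Let $u_1,\dots,u_d>0$, $u:=u_1\cdots u_d$ and $M:=\sum_ju_jP_j$. Using $P_j^2=0$ and $P_j\leq A_j$, we get
$$(M^d)=d!\,uc_0,\qquad(A_0\cdot M^{d-1})\leq(d-1)!\,u\sum_{j=1}^d\frac{c_j}{u_j},$$
and $(M\cdot H_2\cdots H_d)\leq\sum_{j=1}^du_ja_j$. Now (\ref{eqsiu}) with $i=1$ and $A=A_0$ gives
$$a_0c_0\leq\Big(\sum_{j=1}^d\frac{c_j}{u_j}\Big)\Big(\sum_{j=1}^du_ja_j\Big).$$
Take $u_j:=\sqrt{c_j/a_j}$.
\end{proof}

\section{Recursive inequalities for mixed degrees}\label{secrecursive}

\subsection{Mixed degrees}
By the projection formula,
\begin{equation}\label{eqshift}
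(L_{m_1+1}\cdots L_{m_d+1})=\la_d\,(L_{m_1}\cdots L_{m_d}).
\end{equation}
As $L_0$ and $L_1$ are big, there is $K\geq1$ with $L_0\leq KL_1$ and $L_1\leq KL_0$. Pulling back by $f^m$, we get
\begin{equation}\label{eqcompare}
K^{-1}L_m\leq L_{m+1}\leq KL_m\qquad(m\geq0).
\end{equation}
So changing one index by $1$ changes a mixed degree by a factor at most $K$.

The next lemma is \cite[Proposition 3.3]{Xie24}. We include its short proof.

\begin{lem}\label{lemrough}
Let $n_1\geq\dots\geq n_s\geq0$, let $r_1,\dots,r_s\geq1$ have sum $d$, and set $l_t:=r_1+\dots+r_t$. There is $C$, depending only on $d$ and $(L^d)$, such that
$$C^{-1}\la_d^{n_1}\prod_{t=1}^{s-1}\frac{\deg_{l_t}f^{n_1-n_{t+1}}}{\deg_{l_{t+1}}f^{n_1-n_{t+1}}}\leq(L_{n_1}^{r_1}\cdots L_{n_s}^{r_s})\leq C\la_d^{n_s}\prod_{t=1}^{s-1}\deg_{l_t}f^{n_t-n_{t+1}}.$$
\end{lem}

\begin{proof}
Let $R_t:=L_{n_{t+1}}^{r_{t+1}}\cdots L_{n_s}^{r_s}$, $U_t:=(L_{n_t}^{l_t}\cdot R_t)$ and $B_t:=(L_{n_1}^{l_t}\cdot R_t)$. Then $U_1=B_1$ is the given mixed degree, $U_s=\la_d^{n_s}(L^d)$ and $B_s=\la_d^{n_1}(L^d)$.

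Apply (\ref{eqsiu}) with $i=l_t$, $A=L_{n_t}$ and $M=L_{n_{t+1}}$. Next freeze $L_{n_1}^{l_t}$ and apply (\ref{eqsiu}) with $i=r_{t+1}$, $A=L_{n_1}$ and the same $M$. Using (\ref{eqshift}), we get
$$U_t\leq2^d\,\frac{\deg_{l_t}f^{n_t-n_{t+1}}}{(L^d)}\,U_{t+1},\qquad B_{t+1}\leq2^d\,\frac{\deg_{l_{t+1}}f^{n_1-n_{t+1}}}{\deg_{l_t}f^{n_1-n_{t+1}}}\,B_t.$$
Multiply these inequalities over $t$.
\end{proof}

For a subset $I\subseteq\Z_{\geq0}$ with $d$ elements, set
$$\Delta(I):=\Big(\prod_{m\in I}L_m\Big)^{1/2}>0.$$
We write $I_{a\to b}:=(I\setminus\{a\})\cup\{b\}$, and $[a,b]$ for an interval of integers.

\begin{pro}\label{proexchange}
For $d$-element sets $I,J$ and $a\in I\setminus J$,
$$\Delta(I)\Delta(J)\leq\sum_{b\in J\setminus I}\Delta(I_{a\to b})\,\Delta(J_{b\to a}).$$
\end{pro}

\begin{proof}
Freeze the $L_m$ with $m\in I\cap J$, and apply Theorem \ref{thmplucker} in dimension $r=\#(J\setminus I)$. Take $A_0=L_a$, take for $A_1,\dots,A_r$ the $L_b$ with $b\in J\setminus I$, and take for $H_2,\dots,H_r$ the $L_m$ with $m\in I\setminus(J\cup\{a\})$.
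\end{proof}

\subsection{The upper bound by Schur polynomials}

\begin{proof}[Proof of Theorem \ref{thmmain}(1)]
Fix $\epsilon>0$ and set $y_j:=x_j\exp(\epsilon(d+1-2j))$. Then
$$y_1>\dots>y_d>0,\qquad(y_1\cdots y_d)^2=\la_d,\qquad(y_1\cdots y_i)^2>\la_i\quad(0<i<d).$$
For $I=\{m_1>\dots>m_d\}$, put $\nu_j:=m_j-(d-j)$ and $V(I):=\det(y_k^{m_j})_{j,k}$. Let $I_0:=[0,d-1]$. Then $V(I_0)>0$ and
\begin{equation}\label{eqvander}
V(I)=V(I_0)\,s_\nu(y)\geq V(I_0)\,y_1^{\nu_1}\cdots y_d^{\nu_d}>0.
\end{equation}
Set $w(I):=\Delta(I)/V(I)$. We claim that $w(I)\leq w(I_0)$ for every $I$. The theorem follows from this claim by letting $\epsilon\to0$.

\emph{The maximum of $w$ is attained.} By (\ref{eqshift}), $w(I+1)=w(I)$. By Lemma \ref{lemrough} and (\ref{eqvander}), there is $C$ independent of $I$ with
$$w(I)^2\leq C\prod_{i=1}^{d-1}\frac{\deg_if^{m_i-m_{i+1}}}{(y_1\cdots y_i)^{2(m_i-m_{i+1})}}.$$
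Each factor is bounded, and tends to $0$ as $m_i-m_{i+1}\to\infty$. So $w(I)\to0$ as the diameter $m_1-m_d$ tends to infinity. Up to translation there are finitely many sets of a given diameter, so $w$ has a maximum.

\emph{The maximum is attained at an interval.} Among the sets at which $w$ is maximal, choose $I$ of least diameter. Suppose that $I$ is not an interval. Put $a:=\min I$ and $J:=I+1$. We have
\begin{equation}\label{eqpluckerid}
V(I)V(J)=\sum_{b\in J\setminus I}V(I_{a\to b})V(J_{b\to a}).
\end{equation}
To see this, start from the Pl\"ucker identity in which the rows $a$ and $b$ are exchanged in place. Its terms with $b\in I$ vanish. For $b\in J\setminus I$, reordering the rows of the two determinants gives the sign $(-1)^{\kappa+\kappa'}$, where
$$\kappa=\#(I\cap[a+1,b-1]),\qquad\kappa'=\#(J\cap[a+1,b-1])=\#(I\cap[a,b-2]).$$
Since $a$ and $b-1$ both lie in $I$, we have $\kappa=\kappa'$. This proves (\ref{eqpluckerid}).

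By Proposition \ref{proexchange},
$$w(I)^2\,V(I)V(J)\leq\sum_{b\in J\setminus I}w(I_{a\to b})\,w(J_{b\to a})\,V(I_{a\to b})V(J_{b\to a}).$$
All the determinants are positive and $w(I)$ is maximal. Comparing with (\ref{eqpluckerid}), we see that $w(I_{a\to b})=w(I)$ for every $b\in J\setminus I$.

Take for $b$ the least integer greater than $a$ which is not in $I$. Then $b\in J\setminus I$, and $b<\max I$ because $I$ is not an interval. So $I_{a\to b}$ has smaller diameter than $I$, a contradiction. Hence $I$ is a translate of $I_0$, which proves the claim.

For $\nu=(1,\dots,1,0,\dots,0)$ with $i$ ones, we get $q_i\leq\sigma_i(x)$.
\end{proof}

\subsection{Recursive inequalities}
Fix $T>0$ and set $\Delta_T(I):=T^{-\sum_{m\in I}m}\Delta(I)$. For a set $S$ with $d-1$ elements, write $\Delta_T(S,m):=\Delta_T(S\cup\{m\})$ if $m\notin S$, and $\Delta_T(S,m):=0$ if $m\in S$. The following statement is our substitute for the Cayley--Hamilton theorem.

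\begin{pro}\label{prorecursive}
For every such $S$, every $N\geq d$ and every $i=0,\dots,d$,
$$q_iT^{-i}\,\Delta_T(S,N-i)\leq\sum_{j\neq i}q_jT^{-j}\,\Delta_T(S,N-j).$$
\end{pro}

\begin{proof}
We may assume that $a:=N-i\notin S$. Let $W:=[N-d,N]$. By (\ref{eqshift}),
$$\Delta(W\setminus\{N-j\})=q_j\,\la_d^{(N-d)/2}\Delta([0,d-1]).$$
Apply Proposition \ref{proexchange} to $I=S\cup\{a\}$ and $J=W\setminus\{a\}$. Then divide by $\la_d^{(N-d)/2}\Delta([0,d-1])\,T^{N+\sum_{m\in S}m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}(2) and (3)]
For $N\geq d-1$, set
$$M_N:=\max_{I\subseteq[0,N]}\Delta_T(I),\qquad I_{j,N}:=[0,d-j-1]\cup[N-j+1,N].$$
By (\ref{eqcompare}), $\Delta(I_{j,N})^2$ and $\deg_jf^N$ agree up to a bounded factor. Hence
\begin{equation}\label{eqlimit}
\lim_{N\to\infty}\Delta_T(I_{j,N})^{1/N}=x_1\cdots x_j\,T^{-j}.
\end{equation}

If $N\geq d$ and $N\in I\subseteq[0,N]$, then Proposition \ref{prorecursive} with $i=0$ gives $\Delta_T(I)\leq M_{N-1}\sum_{j\geq1}q_jT^{-j}$. So
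$$M_N\leq\max\Big\{1,\sum_{j\geq1}q_jT^{-j}\Big\}\,M_{N-1}.$$
By (\ref{eqlimit}), this factor is at least $\max_jx_1\cdots x_jT^{-j}=\prod_j\max\{1,x_j/T\}$. This proves (2).

Now assume the hypothesis of (3), and let $I\subseteq[0,N]$ satisfy $\Delta_T(I)=M_N$. Suppose that $I$ contains an element $a$ with $d-i\leq a\leq N-i$. Apply Proposition \ref{prorecursive} to $S=I\setminus\{a\}$, with $a+i$ in place of $N$. All the sets which occur lie in $[0,N]$, so
$$q_iT^{-i}M_N\leq M_N\sum_{j\neq i}q_jT^{-j},$$
a contradiction. Hence $I=I_{i,N}$, that is,
\begin{equation}\label{eqmaximizer}
M_N=\Delta_T(I_{i,N}).
\end{equation}
By (\ref{eqlimit}), $x_1\cdots x_jT^{-j}$ is maximal for $j=i$. So $x_{i+1}\leq T\leq x_i$. These inequalities are strict, because the hypothesis is an open condition on $T$.
\end{proof}

\begin{lem}\label{lemoneside}
If $i\geq1$ and the hypothesis of Theorem \ref{thmmain}(3) holds, then
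$$x_1\cdots x_i\leq\sum_{j\geq i}q_jT^{i-j}.$$
\end{lem}

\begin{proof}
Apply Proposition \ref{prorecursive} to $S=I_{i,N}\setminus\{N\}$, with the term $j=0$ on the left. The terms with $1\leq j<i$ vanish, since $N-j\in S$. By (\ref{eqmaximizer}), we get $M_N\leq M_{N-1}\sum_{j\geq i}q_jT^{-j}$. Conclude by (\ref{eqlimit}).
\end{proof}

\subsection{Sharpness}
Powers of elliptic curves are the standard extremal examples for degree growth; compare \cite[Appendix A]{HJ26}.

\begin{exe}\label{exeabelian}
Let $E$ be an elliptic curve with origin $o$. Let $\chi\in\Z[t]$ be monic of degree $d$, with roots $|\xi_1|\geq\dots\geq|\xi_d|>0$. Let $z_0,\dots,z_{d-1}:E^d\to E$ be the projections, and define $z_m$ for $m\geq d$ by the linear recursion with characteristic polynomial $\chi$. Set $f:=(z_1,\dots,z_d):E^d\to E^d$ and $F_m:=z_m^*\sO(o)$, so that $F_m=(f^m)^*F_0$.

An integer matrix $B$ defines an endomorphism of $E^d$ of degree $(\det B)^2$. Hence
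\begin{equation}\label{eqequality}
(F_{\nu_1+d-1}\cdots F_{\nu_d})=s_\nu(\xi_1,\dots,\xi_d)^2.
\end{equation}
For the ample class $H:=F_0+\dots+F_{d-1}$, the degree $\deg_if^n$ is $i!(d-i)!$ times the sum of the squares of the $i\times i$ minors of the matrix of $f^n$. So $x_j=|\xi_j|$.

Take $L:=kF_0+H$ and let $k\to\infty$. By (\ref{eqequality}), the quotient of the two mixed degrees in Theorem \ref{thmmain}(1) tends to $s_\nu(\xi)^2$. In particular $q_i\to|\sigma_i(\xi)|$. In the limit we find the following.
\begin{itemize}
\item If all the $\xi_j$ are positive, then (1) is an equality for every $\nu$.
\item If $\chi=t^d-a$, then (2) is an equality for every $T$.
\item Suppose that $0<i<d$, that the coefficient of $t^{d-i}$ is negative, and that the others are nonnegative. If the interval of those $T$ which satisfy the hypothesis of (3) is nonempty, its endpoints are roots of $\chi$. So this interval is exactly $(x_{i+1},x_i)$.
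\item If $\chi=(t-1)^d$, then $\la_i=1$ and $\hD_i=D_i=\binom di^2$.
\end{itemize}
\end{exe}

\section{Algorithm to compute the dynamical degrees}\label{secalgo}

\subsection{Upper and lower bounds}

\begin{proof}[Proof of Theorem \ref{thmalgo}]
Replacing $f$ by $f^n$, we may assume that $n=1$.

(1) By Theorem \ref{thmmain}(1),
\begin{equation}\label{eqbinom}
q_j\leq\binom djx_1\cdots x_j.
\end{equation}
The sequence $\binom dj^2\la_j$ is log-concave, so it dominates $\hD_j$. The constant is optimal by the last case of Example \ref{exeabelian}.

As $(\hD_j)$ is log-concave, there is $T>0$ such that $\hD_jT^{-2j}$ is maximal for $j=i$. Then $q_jT^{-j}\leq\hD_i^{1/2}T^{-i}$ for all $j=0,\dots,d$. Theorem \ref{thmmain}(2) gives $\la_i^{1/2}T^{-i}\leq d\,\hD_i^{1/2}T^{-i}$.

(2) Set $P:=x_1\cdots x_i$ and $\rho:=x_{i+1}/x_i$. We must show that $|q_i/P-1|\leq4^{d+2}\rho$. Every monomial of $\sigma_i(x)$ other than $P$ is at most $\rho P$. So $q_i\leq(1+2^d\rho)P$.

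For the lower bound we may assume that $\rho<4^{-d-2}$. Take $T:=2^{-d-2}x_i$, so that $x_{i+1}/T=2^{d+2}\rho<2^{-d-2}$. By (\ref{eqbinom}),
$$q_jT^{i-j}\leq\binom dj2^{-d-2}P\quad(j<i),\qquad q_jT^{i-j}\leq\binom dj2^{d+2}\rho P\quad(j>i).$$
Hence $\sum_{j\neq i}q_jT^{i-j}\leq P/4$. Theorem \ref{thmmain}(2) gives $P\leq\sum_{j=0}^dq_jT^{i-j}$, so $q_i\geq3P/4$. Thus the hypothesis of Theorem \ref{thmmain}(3) holds. By Lemma \ref{lemoneside},
$$P\leq q_i+\sum_{j>i}q_jT^{i-j}\leq q_i+4^{d+1}\rho P.\qedhere$$
\end{proof}

\begin{rem}\label{remratio}
We have $\mu_{i+1}/\mu_i=\la_{i-1}\la_{i+1}/\la_i^2$. By Theorem \ref{thmalgo}(1), the numbers $D_j(f^n)$ therefore determine $(\mu_{i+1}/\mu_i)^n$ up to a factor depending only on $d$. So the error in Theorem \ref{thmalgo}(2) can be bounded from the computed data.
\end{rem}

\subsection{Mixed degrees as numbers of solutions}
Let $f:\P^d_\Q\dashrightarrow\P^d_\Q$ be dominant and $L=\sO(1)$. In affine coordinates write $f=F/G$, where $G$ and the components of $F=(F_1,\dots,F_d)$ are integer polynomials.

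Fix $m\geq1$ and $m_1,\dots,m_d\in[0,m]$. Let $u=(u_1,\dots,u_d)$ be a tuple of affine functions on $\A^d$, viewed as a point of $\A^s$ with $s=d(d+1)$. Consider the following system $\Sigma(u)$ in the unknowns $y_0,\dots,y_m\in\A^d$ and $z_0,\dots,z_{m-1}\in\A^1$:
$$z_kG(y_k)=1,\quad y_{k+1}=z_kF(y_k)\quad(0\leq k<m),\qquad u_j(y_{m_j})=0\quad(1\leq j\leq d).$$

\begin{lem}\label{lemcount}
\begin{enumerate}
\item Work over an algebraically closed field over which $F/G$ defines a dominant map. If $\Sigma(u)$ has finitely many solutions, their number is at most the mixed degree $(L_{m_1}\cdots L_{m_d})$ of this map.
\item There is an integer $C$, computable from $F$ and $G$, such that for some $u\in[1,2^{Cm}]^s$ the system $\Sigma(u)$ has exactly $(L_{m_1}\cdots L_{m_d})$ complex solutions.
\end{enumerate}
\end{lem}

\begin{proof}
The first two groups of equations define a dense open subset $U$ of the graph of $(f,\dots,f^m)$. The last group cuts $U$ by members of base point free linear systems in the $|L_{m_j}|$. The number of isolated points of such an intersection is at most the intersection number \cite[Section 12.2]{Ful84}. This proves (1).

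For (2), work over $\C$ and put $N:=(L_{m_1}\cdots L_{m_d})$. Let $W$ be the affine variety of pairs consisting of a point $u$ and a solution of $\Sigma(u)$. It is a vector bundle over $U$, hence irreducible, and it has dimension $s$. By Bertini's theorem, the projection $\pi:W\to\A^s$ is generically finite of degree $N$. By B\'ezout's inequality, $\deg W\leq2^{O(m)}$.

Choose a linear form $\ell$ in the unknowns which generates $\C(W)$ over $\C(\A^s)$. Let $g$ be $\ell$ or one of the $O(m)$ scalar unknowns. The closure of the image of $(g,\pi):W\to\A^{1+s}$ is defined by an irreducible polynomial $R_g(t,u)$ of degree at most $\deg W$. The degree of $R_\ell$ in $t$ is $N$. Let $h(u)$ be the product of the discriminant of $R_\ell$ and of the leading coefficients of all the $R_g$, taken with respect to $t$. Then $h\neq0$ and $\deg h\leq2^{O(m)}$, with a computable constant.

Over $\{h\neq0\}$ all the unknowns are integral, so $\pi$ is finite there and $W$ surjects onto $\{R_\ell=0\}$. Hence the fibers over this set are finite and have at least $N$ points. By (1) they have exactly $N$. Finally, $h$ does not vanish identically on $[1,B]^s$ when $B>\deg h$.
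\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstorage}]
The number of complex solutions of a system of integer polynomial equations, finite or not, can be computed in space polynomial in the size of the system \cite[Section 8]{BC06}. By Lemma \ref{lemcount}, $(L_{m_1}\cdots L_{m_d})$ is the largest finite number of solutions of $\Sigma(u)$ for $u\in[1,2^{Cm}]^s$. Each of these systems has size $O_f(m^2)$, and we can run through them reusing the same space. So the $D_j(f^n)$ can be computed with $O_f(n^{e'})$ storage, for an absolute constant $e'$. Their numerators and denominators have $O_f(n)$ digits.

We know $\la_0=1$ and $\la_d=D_d(f)$ exactly, and Theorem \ref{thmalgo}(1) with $n=1$ bounds the other $\la_i$. Let $0<i<d$ be a break. For $n=1,2,\dots$, compute the $D_j(f^n)$. Stop when Theorem \ref{thmalgo}(2) and Remark \ref{remratio} guarantee that $D_i(f^n)^{1/n}$ is within $2^{-l-1}$ of $\la_i$. Since $\mu_{i+1}<\mu_i$, this happens for some $n=O_f(l)$.

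If $a<i<b$ with $a,b$ consecutive breaks, then $\la_i=(\la_a^{b-i}\la_b^{i-a})^{1/(b-a)}$. So it suffices to know $\la_a$ and $\la_b$ to $l+O_f(1)$ digits. The remaining arithmetic needs space polynomial in $l$, with an absolute exponent.
\end{proof}

\section{Lower semi-continuity of dynamical degrees}\label{seclsc}

\begin{proof}[Proof of Theorem \ref{thmstable}]
Write $\la_i',\mu_i'$ for the invariants of $f'$. The implied constants below depend only on the $\la_j$. After enlarging $C$, we may assume that $n$ is large.

We have $\la_0'=\la_0$ and $\la_d'=\la_d$. Let $0<i<d$ be a break of $f$, and set $\rho:=(\mu_{i+1}/\mu_i)^{1/2}<1$. By Remark \ref{remratio}, $(\mu_{i+1}'/\mu_i')^{n/2}=O(\rho^n)$. Applying Theorem \ref{thmalgo}(2) to both maps gives $(\la_i'/\la_i)^{n/2}=1+O(\rho^n)$. Hence $\la_i'=\la_i+O(\rho^n)$.

If $a<i<b$ with $a,b$ consecutive breaks of $f$, then
$$\la_i'\geq\big({\la_a'}^{\,b-i}{\la_b'}^{\,i-a}\big)^{1/(b-a)},\qquad\la_i=\big(\la_a^{b-i}\la_b^{i-a}\big)^{1/(b-a)}.$$
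So the estimate at the breaks implies the estimate at $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cormodp}]
For large $p$, the reduction of $F/G$ defines the dominant map $f_p$. By \cite[Lemma 5.5]{Xie24}, every mixed degree of $f_p$ is at most the corresponding mixed degree of $f$. In particular $\la_i(f_p)\leq\la_i(f)$.

We use the following result \cite[Theorem 2.1]{DOSS19}. Suppose that $k$ integer polynomials in $M$ variables, of degree at most $\delta\geq2$ and logarithmic height at most $h$, have exactly $N<\infty$ complex zeros. Then there is a positive integer $\mathfrak A$ with
$$\log\mathfrak A\leq\delta^{O(M)}(h+\log2k)$$
such that they have exactly $N$ zeros over $\overline{\F}_p$ for every prime $p\nmid\mathfrak A$.

Apply this to the system given by Lemma \ref{lemcount}(2), with $m=dn$. Here $\delta$ is bounded and $M,k,h$ are $O(n)$. So there is $C_1$, depending only on $f$, such that $\mathfrak A\leq\exp(2^{C_1n})$. By Lemma \ref{lemcount}(1), if $p>\exp(2^{C_1n})$, then $f_p$ and $f$ have the same mixed degrees with indices at most $dn$. In particular $D_j(f_p^n)=D_j(f^n)$ for all $j$.

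Let $n$ be the largest integer with $p>\exp(2^{C_1n})$. Then $n$ is comparable to $\log\log p$, and Theorem \ref{thmstable} gives the result.
\end{proof}

\section{Growth of mixed degrees}\label{secgrowth}
We call \emph{blocks} the maximal intervals of $[1,d]$ on which $x_j$ is constant. Write $x^\nu:=x_1^{\nu_1}\cdots x_d^{\nu_d}$.

\begin{lem}\label{lemschur}
Up to factors bounded above and below independently of $\nu$, the number $s_\nu(x)$ equals
$$x^\nu\prod_{j<k,\ x_j=x_k}(1+\nu_j-\nu_k).$$
\end{lem}

\begin{proof}
Recall that $s_\nu(x)$ is the sum of the weights of the semistandard tableaux of shape $\nu$ with entries in $[1,d]$ \cite[Section I.5]{Mac95}. Such a tableau is determined by the numbers $t_{jk}$, $j<k$, of entries equal to $k$ in row $j$. Its weight is $x^\nu\prod_{j<k}(x_k/x_j)^{t_{jk}}$. Let $\tau$ be the sum of the $t_{jk}$ with $j,k$ in different blocks. The weight is at most $x^\nu\theta^\tau$, for a constant $\theta<1$.

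The tableaux with $\tau=0$ have weight $x^\nu$. By Weyl's dimension formula, applied to each block, their number is $\prod(\nu_j-\nu_k+k-j)/(k-j)$, the product being over $j<k$ in the same block. This gives the lower bound.

For the upper bound, let $\nu_j^{(k)}$ be the number of entries at most $k$ in row $j$. Columns increase strictly, so $\nu_j^{(k-1)}\geq\nu_{j+1}^{(k)}$. Let $j<k$ lie in a block with last element $b$, and put $j':=j+1+b-k$. Then
$$\nu_j^{(k-1)}\geq\nu_{j+1}^{(k)}\geq\dots\geq\nu_{j'}^{(b)}\geq\nu_{j'}-\tau.$$
Hence $t_{jk}\leq\nu_j-\nu_{j'}+\tau$. As $k$ runs through $[j+1,b]$, so does $j'$. The number of tableaux with a given $\tau$ is therefore at most
$$(1+\tau)^{d^2}\prod_{j<k,\ x_j=x_k}(1+\nu_j-\nu_k).$$
Multiply by $x^\nu\theta^\tau$ and sum over $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgrowth}]
By (\ref{eqcompare}), replacing each $m_j$ by $m_j+d-j$ changes the mixed degree by a bounded factor. So the upper bound follows from Theorem \ref{thmmain}(1) with $\nu=m$ and Lemma \ref{lemschur}.

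In particular, $\deg_lf^n=O(\la_l^n)$ when $l$ is a break. For every $l$, the sequence $\binom dl\deg_lf^n/(L^d)$ is submultiplicative by (\ref{eqsiu}), so it is at least $\la_l^n$. Hence $\deg_lf^n$ is comparable to $\la_l^n$ at each break.

We turn to the lower bound. Suppose first that $m_j$ is constant on each block. Let $0=l_0<l_1<\dots<l_s=d$ be the breaks, and let $n_t$ be the value of $m_j$ on the $t$-th block. Lemma \ref{lemrough} bounds the mixed degree from below by a positive constant times
$$\la_d^{n_1}\prod_{t=1}^{s-1}\Big(\frac{\la_{l_t}}{\la_{l_{t+1}}}\Big)^{n_1-n_{t+1}}=\prod_{t=1}^s\Big(\frac{\la_{l_t}}{\la_{l_{t-1}}}\Big)^{n_t}=\prod_{j=1}^d\mu_j^{m_j}.$$

In general, let $B$ be a block. For $j\in B$, let $m^{(j)}$ be obtained from $m$ by replacing every entry indexed by $B$ by $m_j$. This tuple is again non-increasing. Freeze the factors outside $B$ and apply (\ref{eqkt}). It shows that the mixed degree of $m$ is at least the geometric mean of those of the $m^{(j)}$, $j\in B$. Since $\mu_j$ is constant on $B$, the number $\prod_k\mu_k^{m_k}$ equals the corresponding geometric mean. Treating the blocks one after another reduces us to the first case.

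For sharpness, choose positive integers $\xi_1\geq\dots\geq\xi_d$ with the given blocks. In Example \ref{exeabelian}, take $\chi=\prod(t-\xi_j)$ and $L=H\geq F_0$. The upper bound is then attained, by (\ref{eqequality}), (\ref{eqcompare}) and Lemma \ref{lemschur}. For the diagonal endomorphism $(\xi_1,\dots,\xi_d)$ of $E^d$ and the same $L$, the mixed degree is the permanent of $(\xi_j^{2m_k})_{j,k}$. It is at most $d!\prod_j\mu_j^{m_j}$, so the lower bound is attained.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corvolume}]
Up to a factor between $1$ and $d!$, the volume is the sum of the $(L_{m_1}\cdots L_{m_d})$ over $n>m_1\geq\dots\geq m_d\geq0$. Note that $\Lambda=\prod_{\mu_j>1}\mu_j$.

Set $v_j:=n-1-m_j$ if $\mu_j>1$, and $v_j:=m_j$ if $\mu_j<1$. Let $v$ be the sum of these numbers. By Theorem \ref{thmgrowth}, each term is at most
$$C\,\Lambda^n\,n^{r(r-1)}\,\theta^v(1+v)^{d^2}$$
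for a constant $\theta<1$. The sum over the $v_j$ converges, and there are at most $n^r$ choices for the $m_j$ with $\mu_j=1$. This gives the upper bound. The terms with $v=0$ number at least $n^r/r!$, and each is at least a positive constant times $\Lambda^n$. This gives the lower bound.

Finally, take the two examples from the previous proof, with $r$ of the $\xi_j$ equal to $1$ and the others equal to $2$. In the first, the terms with $v=0$ already add up to at least a positive constant times $n^{r^2}\Lambda^n$. In the second, each term is $O(\Lambda^n\theta^v)$, so the volume is $O(n^r\Lambda^n)$.
\end{proof}

\end{document}
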